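\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\sn}{\mathfrak s}
\newcommand{\cC}{\mathcal C}
\newcommand{\met}{\mathsf d}
\newcommand{\e}{\mathsf e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\TCD}{\mathsf{TCD}}
\newcommand{\wTCD}{\mathsf{wTCD}}
\newcommand{\BM}{\mathsf{BM}}
\newcommand{\TGeo}{\mathrm{TGeo}}
\newcommand{\Ent}{\mathrm{Ent}}
\DeclareMathOperator{\spt}{spt}

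\title{Timelike curvature-dimension conditions:\\ independence of the exponent, sharp constants and globalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To define a synthetic lower bound on timelike Ricci curvature one has to choose a transport exponent, an entropy and a family of distortion coefficients. We prove that for $N\ge2$ none of these choices matters. On a globally hyperbolic, regular, measured Lorentzian geodesic space the conditions $\TCD_p(K,N)$, $\TCD^*_p(K,N)$ and $\TCD^e_p(K,N)$ coincide and do not depend on $p$. Timelike geodesics are allowed to branch, and the power cost may be replaced by a general strictly concave cost. For timelike essentially nonbranching spaces we also prove that the sharp condition $\TCD_p(K,N)$ has the local-to-global property. The proof replaces needle decompositions by a duality argument for packing families of geodesics. We give applications to sharp comparison inequalities, to generalized cones and to the synthetic null energy condition.
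\end{abstract}

\tableofcontents

\section{Introduction}

McCann \cite{McC20} and Mondino--Suhr \cite{MS23} showed that a lower bound on the timelike Ricci curvature of a spacetime can be read off from the convexity of an entropy along optimal transports. Cavalletti and Mondino \cite{CM24} turned this into a definition on the Lorentzian length spaces of Kunzinger--S\"amann \cite{KS18}, the entropic timelike curvature-dimension condition $\TCD^e_p(K,N)$. Braun \cite{Bra23} introduced two versions based on the R\'enyi entropy, the reduced condition $\TCD^*_p(K,N)$ and the sharp condition $\TCD_p(K,N)$. The entropic condition is the one usually verified in nonsmooth examples \cite{Ket26,MRS26}, whereas the sharp one directly gives comparison theorems with optimal constants. Each of the three involves an exponent $p\in(0,1)$, and in Lorentzian signature there is no distinguished value of $p$.

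For smooth spacetimes all these conditions agree \cite{McC20,Bra23,BO24}. For nonsmooth spaces three questions arise.
\begin{enumerate}
\item Is the theory independent of $p$? This is among the open problems of \cite{CM22}. It is recorded as a conjecture by Calisti, Ketterer and S\"amann \cite[Sec.\ 2.1]{CKS25}, whose article on generalized cones is our starting point.
\item Do the entropic and the reduced condition imply the sharp one? For timelike nonbranching spaces this is stated as a conjecture in \cite{MRS26}.
\item Does the sharp condition have the local-to-global property? See \cite{Bra23} and \cite[Sec.\ 2.1]{CKS25}.
\end{enumerate}
For essentially nonbranching metric measure spaces, the analogues of (ii) and (iii) form the globalization theorem of Cavalletti--Milman \cite{CM21}, and the analogue of (i) was proved in \cite{ACCMS21}. For timelike essentially nonbranching spaces and a fixed $p$, Braun \cite{Bra23} proved that $\TCD^e_p$, $\TCD^*_p$ and their weak versions agree, and that the reduced condition globalizes. In the introduction of \cite{Akd26}, Akdemir announces a positive answer to (i) under essential nonbranching assumptions.

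Nonbranching is central to all of these results, since it reduces the problem to inequalities along single geodesics. However, it is not preserved under limits, and it already fails for generalized cones over branching fibers. We answer (i) and (ii) without it.

\subsection*{Main results and structure of the article}

Throughout, $X$ is a proper, globally hyperbolic, regular Lorentzian geodesic space with a Radon measure $\m$ of full support. This is the framework of \cite{Bra23}. As in \cite{Bra23,CKS25}, curvature-dimension conditions refer to compactly supported measures.

\begin{thm}[Equivalence and independence of the exponent]\label{th:main}
Let $K\in\R$ and $N\in[2,\infty)$. If $X$ satisfies one of the conditions
\[
\TCD_p(K,N),\qquad \TCD^*_p(K,N),\qquad \TCD^e_p(K,N),
\]
or its weak version, for one $p\in(0,1)$, then it satisfies all three for every $p\in(0,1)$.

The same holds if the costs $\lambda\mapsto\lambda^p/p$ are replaced by the class of all $c\in C^2((0,\infty))$ with $c'>0>c''$.
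\end{thm}

The larger class contains negative exponents, the logarithm, and Orlicz-type costs of the kind studied on smooth spacetimes in \cite{OS26}.

\begin{thm}[Globalization]\label{th:glob}
Let $K\in\R$, $N\in[2,\infty)$ and $p\in(0,1)$. Suppose that $X$ is timelike $p$-essentially nonbranching and satisfies one of $\wTCD_p(K,N)$, $\wTCD^*_p(K,N)$, $\wTCD^e_p(K,N)$ locally. Then $X$ satisfies $\TCD_q(K,N)$ for every $q\in(0,1)$.
\end{thm}

\begin{rem}
Some hypothesis on branching is to be expected in Theorem \ref{th:glob}, in view of Rajala's counterexample in positive signature \cite{Raj16}. We have not seen the work announced in \cite{Akd26}, and Theorem \ref{th:glob} may overlap with it. The bound $N\ge2$ is used once, in Proposition \ref{pr:sharp}. We do not treat $N<2$.
\end{rem}

We take from \cite{Cav14,CM21} the idea of slicing an optimal transport along the level sets of a Kantorovich potential, and of controlling the thickness of the slices by a monotonicity property. The transport within one level set can be made optimal for every cost at once, which is how the exponent disappears.

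When geodesics branch, the slices cannot be decomposed further into needles by the usual construction. Moreover, each use of the curvature hypothesis may change which point is sent where. We therefore never follow a fixed transport. We estimate only the measures of compact sets of intermediate points, and we recover transports from these estimates by duality.

Section \ref{sec:prel} fixes the definitions and Section \ref{sec:pack} contains the duality argument. Section \ref{sec:cal} constructs the slices. Section \ref{sec:slices} proves a sharp $(N-1)$-dimensional inequality for them, and Section \ref{sec:tcd} deduces both theorems. Applications follow in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prel}

\subsection{Lorentzian geodesic spaces}

We write $\met$ for the proper metric, $\le$ and $\ll$ for the causal relations and $\tau$ for the time separation, and we put $X^2_\ll=\{\tau>0\}$. The set $\TGeo(X)$ consists of the continuous curves $\gamma\colon[0,1]\to X$ with
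\[
\tau(\gamma_s,\gamma_t)=(t-s)L(\gamma)\quad\text{for } s<t,\qquad L(\gamma):=\tau(\gamma_0,\gamma_1)>0 .
\]
It carries the uniform topology. Besides the reverse triangle inequality, we use only the following consequences of the standing assumptions \cite{KS18,Bra23}. The relation $\le$ is closed and $\tau$ is finite and continuous. The set $J(A,B)=J^+(A)\cap J^-(B)$ is compact for compact $A,B$. Any $x\ll y$ are joined by an element of $\TGeo(X)$. Finally, by regularity,
\begin{equation}\label{eq:reg}
x\le z\le y,\quad z\notin\{x,y\},\quad \tau(x,z)+\tau(z,y)=\tau(x,y)>0\quad\Longrightarrow\quad x\ll z\ll y .
\end{equation}
For $\Gamma\subseteq X^2_\ll$ let $Z_t(\Gamma)=\{\gamma_t:\gamma\in\TGeo(X),\ (\gamma_0,\gamma_1)\in\Gamma\}$.

\begin{lem}\label{le:cpt}
If $\Gamma\subseteq X^2_\ll$ is compact, then so is $\{\gamma\in\TGeo(X):(\gamma_0,\gamma_1)\in\Gamma\}$.
\end{lem}

\begin{proof}
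The set is closed and its curves stay in a compact set. If it were not equicontinuous, passing to a limit would give $(x,y)\in\Gamma$, $t\in[0,1]$ and $x\le z\le z'\le y$ with $z\ne z'$, $\tau(z,z')=0$ and
\[
\tau(x,z)=\tau(x,z')=t\,\tau(x,y),\qquad \tau(z,y)=\tau(z',y)=(1-t)\tau(x,y).
\]
This contradicts \eqref{eq:reg}, for $(x,z,z')$ if $t>0$ and for $(z,z',y)$ if $t=0$.
\end{proof}

A \emph{plan} is a finite measure $\Pi$ on $\TGeo(X)$. We write $|\Pi|$ for its mass and $\Pi_t=(\e_t)_\sharp\Pi$, where $\e_t(\gamma)=\gamma_t$.

\subsection{Timelike curvature-dimension conditions}

Let $\sn_k$ solve $\sn''+k\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. For $\theta\in(0,1)$ we always write $\theta_0=1-\theta$ and $\theta_1=\theta$. Put $\sigma_k^{(\theta)}(h)=\sn_k(\theta h)/\sn_k(h)$ if $kh^2<\pi^2$, and $+\infty$ otherwise. Put also
\[
\tau^{(\theta)}_{K,N}(h)=\theta^{1/N}\sigma^{(\theta)}_{K/(N-1)}(h)^{1-1/N}.
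\]
By the product formula for the sine, $\log(\sigma^{(\theta)}_k(h)/\theta)$ is a nondecreasing convex function of $kh^2$ that vanishes at $0$. Hence
\begin{equation}\label{eq:coef}
\tau^{(\theta)}_{K,N}\ge\sigma^{(\theta)}_{K/N},\qquad
\big(\tau^{(\theta)}_{K,N}/\theta\big)^N\ge\big(\tau^{(\theta)}_{K,N'}/\theta\big)^{N'}\quad\text{for }N'\ge N .
\end{equation}
Expanding $\log(\sin\sqrt z/\sqrt z)$ at $z=0$ gives, uniformly in $\theta$,
\begin{equation}\label{eq:taylor}
\log\big(\sigma^{(\theta)}_k(h)/\theta\big)=(1-\theta^2)\big(kh^2/6+O(h^4)\big)\qquad\text{as }h\to0 .
\end{equation}

For a finite, compactly supported measure $\mu=\rho\m+\mu^\perp$ let $S_N(\mu)=-\int\rho^{1-1/N}\dd\m$. Let $\Ent(\mu)=\int\rho\log\rho\dd\m$ if $\mu^\perp=0$, and $+\infty$ otherwise, and let $U_N=\exp(-\Ent/N)$. Both $S_N$ and $\Ent$ are additive on mutually singular measures. They are weakly lower semicontinuous on measures supported in a fixed compact set. If a probability measure $\mu$ is concentrated on $E$, Jensen's inequality gives
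\begin{equation}\label{eq:jensen}
\max\{-S_N(\mu),U_N(\mu)\}\le\m(E)^{1/N}.
\end{equation}

A \emph{cost} is a function $c\in C^2((0,\infty))$ with $c'>0>c''$. We set $c(0)=c(0+)\in[-\infty,\infty)$. For $h>0$ define
\[
\cC_h(x,y)=h\,c\big(\tau(x,y)/h\big)\ \text{ if }x\le y,\qquad \cC_h(x,y)=-\infty\ \text{ otherwise},
\]
and let $\cC=\cC_1$. These functions are upper semicontinuous, they are continuous on $X^2_\ll$, and
\begin{equation}\label{eq:super}
\cC_h(x,z)+\cC_{h'}(z,y)\le\cC_{h+h'}(x,y).
\end{equation}
A coupling $\pi$ of compactly supported measures is \emph{$c$-optimal} if $\int\cC\dd\pi$ is finite and maximal. A plan is $c$-optimal if its endpoint coupling is. A $c$-optimal coupling is concentrated on a \emph{$c$-cyclically monotone} Borel set \cite[Thm.\ 6.1.4]{AGS05}. This is a set in which $\sum\cC(x_i,y_{i+1})\le\sum\cC(x_i,y_i)$ for every cyclically indexed finite family $(x_i,y_i)$.

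A pair $(\mu_0,\mu_1)$ is \emph{timelike $c$-dualizable} if some $c$-optimal coupling is concentrated on $X^2_\ll$. It is \emph{strongly} so if, in addition, there is a $c$-cyclically monotone Borel set $\Gamma\subseteq X^2_\ll\cap(\spt\mu_0\times\spt\mu_1)$ such that the optimal couplings are exactly those concentrated on $\Gamma$.

\begin{defi}[\cite{CM24,Bra23}]
$X$ satisfies $\TCD_c(K,N)$ if every timelike $c$-dualizable pair of compactly supported probability measures $\mu_i=\rho_i\m$ is joined by a $c$-optimal plan $\Pi$ such that, for all $\theta\in(0,1)$ and $N'\ge N$,
\begin{equation}\label{eq:TCD}
-S_{N'}(\Pi_\theta)\ge\sum_{i=0,1}\int\tau^{(\theta_i)}_{K,N'}(L(\gamma))\,\rho_i(\gamma_i)^{-1/N'}\dd\Pi(\gamma).
\end{equation}
The condition $\TCD^*_c(K,N)$ has $\sigma_{K/N'}$ in place of $\tau_{K,N'}$. The condition $\TCD^e_c(K,N)$ requires instead, for pairs of finite entropy,
\begin{equation}\label{eq:TCDe}
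U_N(\Pi_\theta)\ge\sum_{i=0,1}\sigma^{(\theta_i)}_{K/N}\big(\|L\|_{L^2(\Pi)}\big)U_N(\mu_i).
\end{equation}
The \emph{weak} versions, with prefix $\mathsf w$, concern only strongly timelike $c$-dualizable pairs. A condition holds \emph{locally} if every point has a neighbourhood such that it holds for the pairs supported there. The plan may leave the neighbourhood. For $c(\lambda)=\lambda^p/p$ we write $p$ in place of $c$.
\end{defi}

The form of \eqref{eq:TCDe} on all subintervals is discussed in Remark \ref{re:sub}. Finally, $X$ is \emph{timelike $c$-essentially nonbranching} if every $c$-optimal plan between compactly supported absolutely continuous measures is concentrated on a nonbranching Borel set. We only use that two curves in such a set coincide if they agree on some $[0,t]$ with $t>0$.

\section{Two packing lemmas}\label{sec:pack}

In this section $E_0,Z,E_1$ are compact metric spaces with finite measures $\n_0,\n,\n_1$. We fix a compact set $T\subseteq E_0\times Z\times E_1$ with the \emph{exchange property}
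\[
(x,z,y),\,(x',z,y')\in T\quad\Longrightarrow\quad(x,z,y')\in T .
\]
Let $T(A,B)$ be the projection of $T\cap(A\times Z\times B)$ to $Z$. The marginals of a measure $P$ on $T$ are denoted by $P_0,P_Z,P_1$. The first lemma is a weighted form of the max-flow min-cut theorem.

\begin{lem}[From sets to measures]\label{le:A}
Let $\mathcal P\neq\emptyset$ be the set of finite measures on $T$ with given marginals on $E_0$ and $E_1$. Let $V\colon T\to(0,\infty)$ be continuous. Suppose that
\[
(VP)(A\times Z\times B)\le\n(T(A,B))
\]
for all $P\in\mathcal P$ and all compact $A,B$. Then $(VP)_Z\le\n$ for some $P\in\mathcal P$.
\end{lem}

\begin{proof}
The set $\{(VP)_Z:P\in\mathcal P\}$ is convex and weakly compact. By the Hahn--Banach theorem it suffices to find, for each continuous $w\ge0$ on $Z$, some $P\in\mathcal P$ with $\int wV\dd P\le\int w\dd\n$.

Let $P$ minimize the \emph{unweighted} integral $\int w\dd P$ over $\mathcal P$. If a measure $Q$ on $T$ has the same end marginals as $VP$, then $P+\eps(Q-VP)\in\mathcal P$ for small $\eps>0$. So $VP$ minimizes the integral of $w$ among measures with its own end marginals.

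Apply Kantorovich duality \cite[Thm.\ 5.10(i)]{Vil09} to the lower semicontinuous cost $\min\{w(z):(x,z,y)\in T\}\in[0,\infty]$, selecting a minimizing $z$ measurably. It shows that $\int wV\dd P$ is the supremum of $\int(F(x)+H(y))V\dd P$ over all continuous $F,H$ with $F(x)+H(y)\le w(z)$ on $T$. For such $F,H$,
\[
\int(F+H)V\dd P\le\int_\R(VP)\big(F\ge r,\ H\ge-r\big)\dd r\le\int_\R\n(T^r)\dd r,
\]
where $T^r=T(\{F\ge r\},\{H\ge-r\})$. If $z\in T^r\cap T^{r'}$, the exchange property gives $(x,z,y')\in T$ with $F(x)\ge r$ and $H(y')\ge-r'$. Hence $r-r'\le w(z)$. By Fubini's theorem the last integral is at most $\int w\dd\n$.
\end{proof}

\begin{lem}[From constant to variable weights]\label{le:B}
Let $M\colon(0,\infty)^2\to(0,\infty)$ be $C^1$, concave, $1$-homogeneous and nondecreasing in each variable. Assume:
\begin{itemize}
\item[$(*)$] for all constants $v_0,v_1>0$ and every $P$ on $T$ with $v_iP_i\le\n_i$, there is $P'$ on $T$ with $P'_i=P_i$ for $i=0,1$ and $M(v_0,v_1)P'_Z\le\n$.
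\end{itemize}
Let $R\subset(0,\infty)$ be a compact interval. Let $\hat P$ be a measure on $T\times R^2$, with coordinates $(x,z,y,v_0,v_1)$, such that $(v_i\hat P)_i\le\n_i$ for $i=0,1$. Then there is $\hat P'$ on $T\times R^2$, with the same laws of $(x,v_0)$ and of $(y,v_1)$ as $\hat P$, such that
\[
\big(M(v_0,v_1)\hat P'\big)_Z\le\n .
\]
\end{lem}

\begin{proof}
We apply Lemma \ref{le:A} with $E_i\times R$ in place of $E_i$. Both the bounds $(v_i\hat P)_i\le\n_i$ and $(*)$ survive restriction to $T\cap(A\times Z\times B)$. So it suffices to prove
\begin{equation}\label{eq:Bgoal}
\int M(v_0,v_1)\dd\hat P\le\n(T(E_0,E_1)).
\end{equation}
We split $T$ into blocks of constant expansion. This is a continuous version of the principal partition from combinatorial optimization \cite{Fuj80}.

\smallskip\noindent{\bf 1.}
Put $\nu=(v_0\hat P)_0$. Among measures $Q$ on $T$ with $Q_0=\nu$ and $Q_1=g\n_1$, choose one that minimizes $\int g^2\dd\n_1$. The projection of $v_0\hat P$ is a competitor with bounded $g$, so a minimizer exists by lower semicontinuity. Let $f(x)$ be the conditional expectation of $g(y)$ given $x$ under $Q$.

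Let $Q'$ be a measure on $T$ such that $Q'_0=\chi\nu$ with $\chi$ bounded, and $Q'_1$ has a density in $L^2(\n_1)$. Comparing $Q$ with $Q+\eps(Q'-\chi Q)$ gives $\int g(y)\dd Q'\ge\int f(x)\dd Q'$. This also applies to every restriction of $Q'$, so
\begin{equation}\label{eq:order}
g(y)\ge f(x)\qquad Q'\text{-a.e.}
\end{equation}
Taking $Q'=Q$ shows that $f(x)=g(y)\in(0,\infty)$ holds $Q$-a.e. Moreover, \eqref{eq:order} holds $\hat P$-a.e.

\smallskip\noindent{\bf 2.}
Fix $q>1$. For $j\in\mathbb Z$ let $Q^j$ be the restriction of $Q$ to $\{q^{j-1}<f\le q^j\}$. Then $Q^j_0\le\n_0$ and $q^{-j}Q^j_1\le\n_1$. By $(*)$ there is $P^j$ with the same end marginals and $M(1,q^{-j})P^j_Z\le\n$.

The measures $P^j_Z$ are mutually singular. Indeed, suppose that $P^j_Z\wedge P^l_Z\ne0$ with $j>l$. Glue the first half of $P^j$ to the second half of $P^l$ along this measure. By the exchange property we obtain a nonzero measure on $T$, and it violates \eqref{eq:order}. Therefore
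\[
\n(T(E_0,E_1))\ge\sum_jM(1,q^{-j})|Q^j|\ge q^{-1}\int M(1,1/f)\dd Q .
\]

\smallskip\noindent{\bf 3.}
Let $M_0(r),M_1(r)\ge0$ be the two partial derivatives of $M$ at $(1,1/r)$. By concavity and homogeneity, $M_1$ is nondecreasing and $M(v_0,v_1)\le M_0(r)v_0+M_1(r)v_1$, with equality at $(1,1/r)$. Take $r=f(x)$ and use \eqref{eq:order} for $\hat P$. This gives
\[
\int M\dd\hat P\le\int M_0(f)\dd\nu+\int_{\{g>0\}}M_1(g)\dd\n_1=\int\Big(M_0(f)+\frac{M_1(f)}f\Big)\dd Q=\int M(1,1/f)\dd Q .
\]
Letting $q\downarrow1$ in step 2 proves \eqref{eq:Bgoal}.
\end{proof}

\section{Calibrated families of geodesics}\label{sec:cal}

We fix a cost $c$. No curvature bound is assumed in this section.

\subsection{Potentials and concatenation}

Since $\cC$ takes the value $-\infty$, Kantorovich potentials need not exist in general. On compact timelike sets Rockafellar's chain construction still works.

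\begin{lem}[Potentials]\label{le:pot}
Let $\Gamma\subseteq X^2_\ll$ be compact and $c$-cyclically monotone, with projections $A_0,A_1$. Then there are $\varphi\in C(A_0)$ and $\psi\in C(A_1)$ with
\begin{equation}\label{eq:pot}
\psi(y)-\varphi(x)\ge\cC(x,y)\qquad\text{on }A_0\times A_1,
\end{equation}
and with equality on $\Gamma$.
\end{lem}

\begin{proof}
For $g=(x,y)$ and $g'=(x',y')$ in $\Gamma$ put $W(g,g')=\cC(x,y')-\cC(x',y')$. The weight of a chain $g_0,\dots,g_n$, $n\geq0$, is $\sum W(g_i,g_{i+1})$. Closed chains have weight at most $0$, and $W\le W_0$ for some constant $W_0\ge0$.

Partition $\Gamma$ into finitely many, say $q$, pieces such that $W\ge-1$ on pairs from the same piece. A chain with both ends in one piece has weight at most $1$. Any chain splits into at most $q$ such chains, joined by single steps: repeatedly proceed to the last visit to the current piece. Hence the supremum $F(g)$ of the weights of chains ending at $g$ is finite. It satisfies $F(g')\ge F(g)+W(g,g')$.

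Set $\varphi(x)=F(g)$ and $\psi(y)=F(g)+\cC(g)$. Then \eqref{eq:pot} holds, and
\[
\varphi(x')-\varphi(x)\ge\cC(x,y')-\cC(x',y'),\qquad\psi(y')-\psi(y)\ge\cC(x,y')-\cC(x,y).
\]
The same inequalities hold with $g$ and $g'$ interchanged. Since $\cC$ is uniformly continuous near $\Gamma$, the functions $\varphi$ and $\psi$ are well defined and continuous.
\end{proof}

\begin{defi}
Let $\varphi,\psi$ be continuous functions on compact sets $A_0,A_1$ that satisfy \eqref{eq:pot}, and let $0<\lambda_-\le\lambda_+$. The associated \emph{calibrated family} is
\[
G=\big\{\gamma\in\TGeo(X):\gamma_i\in A_i,\ L(\gamma)\in[\lambda_-,\lambda_+],\ \psi(\gamma_1)-\varphi(\gamma_0)=c(L(\gamma))\big\}.
\]
We put $D_t=\e_t(G)$ and $f_t(\gamma)=\varphi(\gamma_0)+t\,c(L(\gamma))$.
\end{defi}

The family $G$ is compact by Lemma \ref{le:cpt}. Let $\gamma,\eta\in G$ and $t,t'\in[0,1]$ with $\gamma_t\le\eta_{t'}$. Then
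\begin{equation}\label{eq:basic}
\psi(\eta_1)-\varphi(\gamma_0)\ge c(\tau(\gamma_0,\eta_1))\ge c\big(tL(\gamma)+\tau(\gamma_t,\eta_{t'})+(1-t')L(\eta)\big).
\end{equation}
For $t\le t'$, a \emph{concatenation} is a continuous curve that follows $\gamma$ on $[0,t]$, an arbitrary timelike geodesic on $[t,t']$ if $t<t'$, and $\eta$ on $[t',1]$.

\begin{lem}[Concatenation]\label{le:conc}
In this situation the following hold.
\begin{enumerate}
\item If $t<t'<1$, then $f_{t'}(\eta)-f_t(\gamma)\ge\cC_{t'-t}(\gamma_t,\eta_{t'})$. In case of equality, $\tau(\gamma_t,\eta_{t'})=(t'-t)L(\eta)$ and every concatenation belongs to $G$.
\item If $s\in(0,1)$ and $f_s(\eta)\le f_s(\gamma)$, then
\[
\tau(\gamma_t,\eta_{t'})\le(t'-s)L(\eta)-(t-s)L(\gamma).
\]
In case of equality, $\gamma$ and $\eta$ have the same $L$ and $f_s$, we have $t\le t'$, and every concatenation is an element of $G$ with these values of $L$ and $f_s$.
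\end{enumerate}
\end{lem}

\begin{proof}
For (i), use concavity to bound the right side of \eqref{eq:basic} from below by
\[
t\,c(L(\gamma))+\cC_{t'-t}(\gamma_t,\eta_{t'})+(1-t')c(L(\eta)).
\]
For (ii), the left side of \eqref{eq:basic} equals
\[
f_s(\eta)-f_s(\gamma)+s\,c(L(\gamma))+(1-s)c(L(\eta))\le c\big(sL(\gamma)+(1-s)L(\eta)\big),
\]
and $c$ is strictly increasing.

In either case, equality forces equality throughout \eqref{eq:basic}. By strict concavity all pieces of a concatenation then have speed $L(\eta)$, and $\tau(\gamma_0,\eta_1)=L(\eta)$. By the reverse triangle inequality the concatenation is a geodesic, and so it lies in $G$.
\end{proof}

Take $t=t'=s$ in (ii). We see that two elements of $G$ that meet at a time $t\in(0,1)$ have the same $L$ and $f_t$, and can be concatenated there within $G$. In particular, $f_t$ is a continuous function on $D_t$. Moreover, for $0\le t_0<t<t_1\le1$ the set
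\[
T=\{(\gamma_{t_0},\gamma_t,\gamma_{t_1}):\gamma\in G\}
\]
has the exchange property. For such a triple of times we write $h=t_1-t_0$ and $t=t_0+\theta h$.

Let $\Pi$ be a plan on $G$, and let $P$ be a measure on $T$ with end marginals $\Pi_{t_0}$ and $\Pi_{t_1}$. We can lift $P$ to $G$ by a Borel section, and glue the result to $\Pi$ at the times $t_0$ and $t_1$. This gives a plan on $G$ that induces $P$, and whose restrictions to $[0,t_0]$ and to $[t_1,1]$ have the same laws as before. We call this \emph{modifying $\Pi$ on $(t_0,t_1)$}.

\subsection{The slice measures}

Let $D=\{(t,\gamma_t):0<t<1,\ \gamma\in G\}$. Fix a \emph{reference time} $s\in(0,1)$ that is a Lebesgue point of $t\mapsto1_{D_t}\in L^1(\m)$. Almost every $s$ qualifies. By the above,
\[
\lambda(t,\gamma_t)=L(\gamma),\qquad a(t,\gamma_t)=f_s(\gamma),\qquad u(t,\gamma_t)=(t-s)L(\gamma)
\]
are well-defined continuous functions on $D$. For $x\in X$ let $D^x=\{t:(t,x)\in D\}$.

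\begin{lem}\label{le:sec}
Fix $x$, and let $t<t'$ belong to $D^x$ and to a fixed compact subinterval of $(0,1)$. Write $\Delta$ for increments from $t$ to $t'$. Then:
\begin{enumerate}
\item $\Delta\lambda=O(\Delta t)$;
\item $\Delta u/(\lambda(t',x)\Delta t)$ lies between $s/t$ and $(1-s)/(1-t)$;
\item $-\Delta a/\Delta u=c'(\lambda(t,x))+O(\Delta t)$, and this ratio is bounded below by a positive constant.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\alpha=t\lambda(t,x)$ and $\beta=(1-t)\lambda(t,x)$, and define $\alpha',\beta'$ in the same way at $t'$. Apply \eqref{eq:basic} to the two geodesics through $x$, in both orders, and add. This gives
\[
c(\alpha+\beta)+c(\alpha'+\beta')\ge c(\alpha+\beta')+c(\alpha'+\beta),
\]
so $\Delta\alpha\,\Delta\beta\le0$. Since $\alpha/\beta<\alpha'/\beta'$, we get $\Delta\alpha\ge0\ge\Delta\beta$. Now (i) and (ii) follow from the identities
\[
\Delta\lambda=\Delta\alpha-|\Delta\beta|,\qquad\Delta u=(1-s)\Delta\alpha+s|\Delta\beta|,\qquad\lambda(t',x)\Delta t=(1-t)\Delta\alpha+t|\Delta\beta| .
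\]
Treating the same two inequalities separately, as in the proof of Lemma \ref{le:conc}(ii), gives
\[
c(\alpha'+\beta)-c(\alpha'+\beta-\Delta u)\le-\Delta a\le c(\alpha+\beta'+\Delta u)-c(\alpha+\beta').
\]
All four arguments of $c$ equal $\lambda(t,x)+O(\Delta t)$ and lie in a fixed compact subset of $(0,\infty)$. This proves (iii).
\end{proof}

Thus $a(\cdot,x)$ is strictly decreasing and locally bi-Lipschitz on $D^x$. Call $(t,x)\in D$ \emph{regular} if $t$ is a density point of $D^x$ and $\lambda(\cdot,x)$ has a derivative $\dot\lambda$ at $t$ relative to $D^x$. The regular points form a Borel set of full $\mathrm dt\otimes\m$-measure in $D$. At such points put
\[
\omega=\dot u/\lambda=1+(t-s)\dot\lambda/\lambda .
\]
Put $\omega=1$ on the rest of $D$, and $\omega=0$ off $D$. On $D$ the value $\omega(t,x)$ lies between $s/t$ and $(1-s)/(1-t)$.

We have $\dot a=-\lambda c'(\lambda)\omega$ at regular points. The one-dimensional change of variables formula shows that the injective map $\Psi(t,x)=(a(t,x),x)$ satisfies
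\begin{equation}\label{eq:cov}
\Psi_\sharp\big(\lambda c'(\lambda)\,\omega\dd t\otimes\m\big)=(\mathrm da\otimes\m)|_{\Psi(D)} .
\end{equation}

\begin{defi}[Slices and good times]
The \emph{slice measures} are $\n_t=\omega(t,\cdot)\m$. In particular $\n_s=\m|_{D_s}$. A time $t\in(0,1)$ is \emph{good} if it is a Lebesgue point of $r\mapsto\omega(r,\cdot)\in L^1(\m)$ and, in case $t\ne s$, the point $(t,x)$ is regular for $\m$-a.e.\ $x\in D_t$.
\end{defi}

Almost every time is good. By the bounds on $\omega$, so is $s$. The next lemma plays the role of the third-order estimate of \cite{CM21}.

\begin{lem}[Monotonicity]\label{le:mono}
Let $\gamma\in G$ and $s<t<t'<1$, and suppose that $(t,\gamma_t)$ and $(t',\gamma_{t'})$ are regular. With $\theta=(t-s)/(t'-s)$ we have
\[
\frac1{\omega(t,\gamma_t)}\ge1-\theta+\frac\theta{\omega(t',\gamma_{t'})}.
\]
\end{lem}

\begin{proof}
Since $1/\omega=1-(t-s)\dot\lambda/\dot u$, we have to show that $\dot\lambda/\dot u$ is at least as large at $(t',\gamma_{t'})$ as at $(t,\gamma_t)$. Put $x=\gamma_t$, $x'=\gamma_{t'}$, $a_0=f_s(\gamma)$ and $l=L(\gamma)$.

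Regard $u(\cdot,x)$ and $-1/c'(\lambda(\cdot,x))$ as functions $u_x$ and $g_x$ of the variable $a$. Their domain has $a_0$ as a density point. By Lemma \ref{le:sec}, near $a_0$ they are Lipschitz and satisfy
\[
u_x(\tilde a)-u_x(a)=g_x(a)(\tilde a-a)+O(|\tilde a-a|^2).
\]
Extend both affinely across the gaps of the domain. Then $u_x'=g_x$ a.e.\ on the domain, and $u_x'-g_x=O(|I|)$ on a gap $I$. The gaps between $a_0$ and $a$ have total length $o(|a-a_0|)$, and $g_x$ is differentiable at $a_0$. Integration gives
\[
u_x(a)=u_x(a_0)-\frac{a-a_0}{c'(l)}+\frac{|c''(l)|}{2c'(l)^3}\,\frac{\dot\lambda}{\dot u}(t,x)\,(a-a_0)^2+o(|a-a_0|^2).
\]
The same expansion holds at $(t',x')$.

The two domains have common points $a\ne a_0$ arbitrarily close to $a_0$. At these points Lemma \ref{le:conc}(ii) gives
\[
u_{x'}(a)-u_x(a)\ge\tau(x,x')=u_{x'}(a_0)-u_x(a_0).
\]
Comparing the quadratic terms proves the claim.
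\end{proof}

\section{From the weak conditions to the slices}\label{sec:slices}

\subsection{A Brunn--Minkowski property at small scales}

Let $b$ be a second cost. A compact set $\Gamma\subseteq X^2_\ll$ is a \emph{$b$-contact set} if there are continuous functions on its projections that satisfy \eqref{eq:pot} for the cost $b$, with equality exactly on $\Gamma$. If a coupling is concentrated on such a set, then the $b$-optimal couplings of its marginals are exactly those concentrated on $\Gamma$. In particular, the marginals are strongly timelike $b$-dualizable.

The curvature hypothesis enters only through the following property. It is a relative of the strong Brunn--Minkowski inequalities of \cite{MPR22,Far26}.

\begin{defi}
$X$ satisfies $\BM_b(K,N)$ if for every compact $\mathcal K\subseteq X$ there is $\delta_0>0$ with the following property. Let $\Gamma\subseteq\mathcal K^2$ be a $b$-contact set on which $\met\le\delta_0$. Let $\pi$ be a measure on $\Gamma$ whose marginals satisfy $v_i\pi_i\le\m$ for constants $v_0,v_1>0$. Then for all $\theta\in(0,1)$
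\begin{equation}\label{eq:BM}
\m(Z_\theta(\Gamma))\ge|\pi|\Big(\sum_{i=0,1}v_i^{1/N}\min_\Gamma\sigma^{(\theta_i)}_{K/N}(\tau)\Big)^N .
\end{equation}
\end{defi}

\begin{lem}\label{le:hyp}
Each of $\wTCD^*_b(K,N)$ and $\wTCD^e_b(K,N)$ implies $\BM_b(K,N)$. If $X$ is timelike $b$-essentially nonbranching, then so do their local versions.
\end{lem}

\begin{proof}
Apply the hypothesis to the marginals of $\pi/|\pi|$, whose densities are at most $(v_i|\pi|)^{-1}$. The resulting plan $\Pi$ has its endpoints in $\Gamma$. By \eqref{eq:jensen}, the measure of every Borel set carrying $\Pi_\theta$ is at least the right side of \eqref{eq:BM}.

In the local case, let $4\delta_0$ be a Lebesgue number for the cover of $\mathcal K$ by the given neighbourhoods. Partition the second projection of $\Gamma$ into finitely many Borel sets $B_j$ of diameter at most $\delta_0$. The previous argument applies to each nonzero $\pi|_{X\times B_j}$ and gives a plan $\Pi^j$. It suffices to show that the measures $\Pi^j_\theta$ are mutually singular, since the estimates then add up.

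Suppose that $\nu=\Pi^j_\theta\wedge\Pi^l_\theta\ne0$ with $j\ne l$. Choose $\gamma_\theta$ according to $\nu/|\nu|$. Given $\gamma_\theta$, choose the past according to $\Pi^j$. Independently, choose the future according to $\Pi^j$ or $\Pi^l$, each with probability $\frac12$. By Lemma \ref{le:conc} for the cost $b$, this plan has its endpoints in $\Gamma$. It is therefore optimal, and its end marginals are absolutely continuous. Given the past, its final point lies in each of $B_j$ and $B_l$ with probability $\frac12$. This contradicts essential nonbranching.
\end{proof}

From now until the end of the proof of Proposition \ref{pr:one} we assume $\BM_b(K,N)$ with $N\ge2$, and we fix a calibrated family $G$ for the cost $c$. Let $\mathcal K$ be the closed unit neighbourhood of $\bigcup_tD_t$, and let $\delta_0$ be its scale. Fix $\delta\in(0,\frac12)$ such that $4|K|\lambda_+^2\delta^2<N$ and $\met(\gamma_r,\gamma_{r'})\le\delta_0/2$ for all $\gamma\in G$ and $|r-r'|\le2\delta$.

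\subsection{Measure contraction along a calibrated family}

\begin{lem}\label{le:mcp}
Let $0\le t_0<t<t_1<1$ with $h\le\delta$. Put $k_0=-4|K|\lambda_+^2/N$ and
\[
\beta=\big(\sn_{k_0}(t_1-t)/\sn_{k_0}(t_1-t_0)\big)^N.
\]
Let $\Pi$ be a plan on $G$, and let $v\colon D_{t_0}\to(0,\infty)$ be continuous with $v\Pi_{t_0}\le\m$. Then $\Pi$ can be modified on $(t_0,t_1)$ so that $(\e_t)_\sharp(\beta v(\gamma_{t_0})\Pi)\le\m$. The time-reversed statement holds as well.
\end{lem}

\begin{proof}
All assumptions are invariant under time reversal, so we prove the first statement. By Lemma \ref{le:A} it suffices to show
\[
\m(T(A,B))\ge\beta\,\m(A)
\]
for compact $A\subseteq D_{t_0}$ and $B\subseteq D_{t_1}$ such that each point of $A$ is joined to $B$ by a curve of $G$. Following \cite{CH15}, we approximate $B$ by finite sets.

\smallskip\noindent{\bf 1.}
Let $y\in B$ and let $A'\subseteq A$ be compact, with $0<\tau(\cdot,y)<2\lambda_+h$ and $\met(\cdot,y)<\delta_0$ on $A'$. We claim that
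\begin{equation}\label{eq:point}
\m(Z_\theta(A'\times\{y\}))\ge\beta\,\m(A').
\end{equation}
Assume $\m(A')>0$, and let $B'$ be a small closed ball around $y$. The function $b\circ\tau$ is continuous on $A'\times B'\subseteq X^2_\ll$. By Kantorovich duality, an optimal coupling of the normalized restrictions of $\m$ to $A'$ and $B'$ is concentrated on a $b$-contact set. Apply \eqref{eq:BM} with $v_0=\m(A')$ and drop the term $i=1$. Shrinking $B'$ to $y$ gives \eqref{eq:point}, by Lemma \ref{le:cpt}.

\smallskip\noindent{\bf 2.}
On $A\times B$ consider the upper semicontinuous function
\[
H(x,y)=\cC_h(x,y)-f_{t_1}(y)+f_{t_0}(x).
\]
By Lemma \ref{le:conc}(i), $H\le0$, and the zero set $R$ of $H$ consists of the pairs joined by $G$. Moreover $Z_\theta(R)=T(A,B)$.

The function $H$ is continuous near $R$. Given $\eps>0$, we can therefore choose $y_1,\dots,y_n\in B$ with $\max_jH(\cdot,y_j)>-\eps$ on $A$. Next choose numbers $q_j$ with $|q_j-f_{t_1}(y_j)|<\eps$ such that the sets
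\begin{equation}\label{eq:ties}
\{z:z\ll y_j,\ z\ll y_l,\ \cC_{t_1-t}(z,y_j)-\cC_{t_1-t}(z,y_l)=q_j-q_l\},\qquad j\ne l,
\end{equation}
are $\m$-null. This excludes only countably many values of each difference $q_j-q_l$.

Partition $A$ into Borel sets $A^j$ on which the index $j$ maximizes $\cC_h(\cdot,y_j)-q_j$. Then $H\ge-3\eps$ on $A^j\times\{y_j\}$, so these sets approach $R$ uniformly as $\eps\to0$. For small $\eps$, step 1 thus applies to all compact subsets of $A^j$. Also, the sets $Z^j=Z_\theta(A^j\times\{y_j\})$ lie in any prescribed neighbourhood of $T(A,B)$.

If $z\in Z^j$, then $j$ maximizes $\cC_{t_1-t}(z,y_j)-q_j$, because \eqref{eq:super} is an equality along geodesics. Hence $Z^j\cap Z^l$ is contained in the null set \eqref{eq:ties}. Summing \eqref{eq:point} over $j$ and shrinking the neighbourhood finishes the proof.
\end{proof}

\begin{cor}\label{co:ext}
For every $t\in(0,1)$ there is a plan $\Lambda^t$ on $G$ with $\Lambda^t_t=\m|_{D_t}$ and $\Lambda^t_r\le(1+o(1))\m$ as $r\to t$.
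\end{cor}

\begin{proof}
Lift $\m|_{D_t}$ to $G$. Fix $t_1\in(t,1)$ with $t_1-t\le\delta$, and a grid $t=r_0<\dots<r_n<t_1$. Apply Lemma \ref{le:mcp} successively to the triples $(r_{j-1},r_j,t_1)$. The factors $\beta$ telescope. At each grid point $r$ the marginal is therefore at most $(\sn_{k_0}(t_1-t)/\sn_{k_0}(t_1-r))^N\m$. Do the same to the left of $t$, and take a weak limit along nested grids with dense union. The bound extends to all $r$ near $t$ by continuity.
\end{proof}

\subsection{The sharp inequality for the slices}

Put $\bar\kappa=\min\{K\lambda^2:\lambda\in[\lambda_-,\lambda_+]\}$. The next proposition transfers information from the cost $b$ to the cost $c$.

\begin{prop}[Change of cost]\label{pr:slab}
Let $t_0<t<t_1$ be good times with $h\le\delta$, and let $A,B$ be compact. Let $\Pi$ be a plan on $G$ that is concentrated on $\{\gamma_{t_0}\in A,\ \gamma_{t_1}\in B\}$. Suppose that $v_i\Pi_{t_i}\le\n_{t_i}$ for constants $v_0,v_1>0$. Then for all $w_0,w_1>0$
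\begin{equation}\label{eq:slab}
(\theta_0w_0+\theta_1w_1)\,\n_t(T(A,B))\ge|\Pi|\,\Sigma,\qquad\Sigma:=\Big(\sum_{i=0,1}\sigma^{(\theta_i)}_{\bar\kappa/N}(h)(w_iv_i)^{1/N}\Big)^N .
\end{equation}
\end{prop}

\begin{proof}
{\bf 1. Extending the plan.}
Keep $\Pi$ on $[t_0,t_1]$. Choose the part before $t_0$ according to the conditional law of $\Lambda^{t_0}$ given $\gamma_{t_0}$. Choose the part after $t_1$ in the same way from $\Lambda^{t_1}$. Write $\omega_i=\omega(t_i,\gamma_{t_i})$. As $r\to t_i$ from outside $[t_0,t_1]$, we then have
\begin{equation}\label{eq:outer}
(\e_r)_\sharp\big(v_i\,\omega_i^{-1}\Pi\big)\le(1+o(1))\m .
\end{equation}
In particular, the measures $\Pi_r$ have uniformly bounded densities for these $r$.

\smallskip\noindent{\bf 2. Thickening the end slices.}
Let $\eps>0$ be small. Choose finitely many disjoint compact intervals $I\subseteq[\lambda_-,\lambda_+]$ of length at most $\eps^2$ that carry all but $\eps$ of $L_\sharp\Pi$. Choose a point $l=l_I$ in each. Below, $o(1)$ refers to $\eps\to0$ and is uniform in $I$.

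For $\xi\in[0,1]$ define the levels
\[
u_0(\xi)=l\big(t_0-s+\eps w_0(\xi-2)\big),\qquad u_1(\xi)=l\big(t_1-s+\eps w_1(\xi+1)\big).
\]
A curve $\gamma\in G$ with $L(\gamma)\in I$ reaches the level $u=u_i(\xi)$ at the time $r_i=r_i(\gamma,\xi)=s+u_i(\xi)/L(\gamma)$. We have
\[
r_0=t_0+\eps w_0(\xi-2)+O(\eps^2)<t_0,\qquad r_1=t_1+\eps w_1(\xi+1)+O(\eps^2)>t_1 .
\]
Under $\Pi\otimes\mathrm d\xi$ and given $\gamma$, the time $r_i$ is uniformly distributed on an interval of length $(1+o(1))\eps w_i$.

For $g\in C_c(X)$ we can estimate
\[
|\omega(r_i,\gamma_{r_i})-\omega_i|\le|\omega(r_i,\cdot)-g|(\gamma_{r_i})+|g(\gamma_{r_i})-g(\gamma_{t_i})|+|g-\omega(t_i,\cdot)|(\gamma_{t_i}).
\]
The densities are bounded and $t_i$ is a Lebesgue point. So the upper limit of the integral of the right side is at most a constant times $\|g-\omega(t_i,\cdot)\|_{L^1(\m)}$. It follows that $\omega(r_i,\gamma_{r_i})-\omega_i\to0$ in measure. After discarding a set of measure $o(1)$, we may assume $\omega(r_i,\gamma_{r_i})\ge(1-o(1))\omega_i$ for $i=0,1$.

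Let $P^I$ be the remaining part of $\Pi\otimes\mathrm d\xi$ on which $L\in I$. Then $\sum_I|P^I|=|\Pi|-o(1)$. By \eqref{eq:outer}, the law of $(r_i,\gamma_{r_i})$ under $P^I$ is at most
\[
\frac{1+o(1)}{\eps w_iv_i}\,1_{\{\lambda\in I\}}\,\omega\dd r\otimes\m .
\]
Now apply \eqref{eq:cov}. The law of $(f_s(\gamma),\gamma_{r_0},\gamma_{r_1})$ under $P^I$ disintegrates as $\mathrm da\otimes\pi^a$, and for a.e.\ $a$ the marginals of $\pi^a$ satisfy
\begin{equation}\label{eq:pia}
(1-o(1))\,\eps\,l\,c'(l)\,w_iv_i\,\pi^a_i\le\m .
\end{equation}

\smallskip\noindent{\bf 3. Each $\pi^a$ is concentrated on a $b$-contact set.}
Let $A^\eps,B^\eps$ be closed neighbourhoods of $A,B$ of radius $o(1)$ that contain the points $\gamma_{r_0},\gamma_{r_1}$ from step 2. Define the compact set
\[
\Gamma^a=\big\{(\eta_{r_0(\eta,\xi)},\eta_{r_1(\eta,\xi)}):\eta\in G,\ f_s(\eta)=a,\ L(\eta)\in I,\ \xi\in[0,1]\big\}\cap(A^\eps\times B^\eps).
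\]
It carries $\pi^a$. Since $\Psi$ is injective, the parameter $\xi$ is a well-defined continuous function of either endpoint.

The function $j(\xi,\xi')=b(u_1(\xi')-u_0(\xi))$ satisfies $\partial_1\partial_2j>0$. Put
\[
\Phi_0(\xi)=-\int_0^\xi\partial_1j(z,z)\dd z,\qquad\Phi_1(\xi)=\Phi_0(\xi)+j(\xi,\xi).
\]
Then
\[
\Phi_1(\xi')-\Phi_0(\xi)-j(\xi,\xi')=\int_\xi^{\xi'}\big(\partial_1j(z,\xi')-\partial_1j(z,z)\big)\dd z\ge0,
\]
with equality only if $\xi=\xi'$.

Let $x\le y$ lie in the first and the second projection of $\Gamma^a$, with parameters $\xi$ and $\xi'$. Lemma \ref{le:conc}(ii) gives $\tau(x,y)\le u_1(\xi')-u_0(\xi)$. Hence
\[
b(\tau(x,y))\le\Phi_1(\xi')-\Phi_0(\xi).
\]
Equality holds on $\Gamma^a$. Conversely, equality forces $\xi=\xi'$ and equality in Lemma \ref{le:conc}(ii), and a concatenation then shows that $(x,y)\in\Gamma^a$. So $\Gamma^a$ is a $b$-contact set.

On $\Gamma^a$ we have $\met\le\delta_0$ and $\tau=lh+O(\eps)$. By \eqref{eq:BM} and \eqref{eq:pia},
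\begin{equation}\label{eq:lower}
\m(Z_\theta(\Gamma^a))\ge(1-o(1))\,\eps\,l\,c'(l)\,|\pi^a|\,\Sigma .
\end{equation}

\smallskip\noindent{\bf 4. Returning to the middle slice.}
By Lemma \ref{le:conc}(ii), every geodesic with endpoints in $\Gamma^a$ is a segment of some $\eta\in G$ with $f_s(\eta)=a$ and $L(\eta)\in I$. Its $\theta$-intermediate point is $\eta_r$ with $r=\theta_0r_0+\theta_1r_1$. These times $r$ lie in an interval $W$ that does not depend on $I$ or $a$. It has length $\eps(\theta_0w_0+\theta_1w_1)+O(\eps^2)$ and lies within $O(\eps)$ of $t$.

Let $U\supseteq T(A,B)$ be open. By compactness of $G$, all these points $\eta_r$ lie in $U$ once $\eps$ is small. Thus
\[
\{a\}\times Z_\theta(\Gamma^a)\subseteq\Psi\big(D\cap(W\times U)\cap\{\lambda\in I\}\big).
\]
Integrate \eqref{eq:lower} in $a$, use \eqref{eq:cov} again, and cancel $l\,c'(l)$. Summing over the disjoint intervals $I$ gives
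\[
\int_W\n_r(U)\dd r\ge(1-o(1))\,\eps\,|\Pi|\,\Sigma .
\]
Divide by $\eps$ and let $\eps\to0$, using that $t$ is good. Shrinking $U$ to $T(A,B)$ proves \eqref{eq:slab}.
\end{proof}

We now fix $\kappa<\min\{\bar\kappa,(N-1)\pi^2\}$ and put $k=\kappa/(N-1)$.

\begin{prop}[Gain of one dimension]\label{pr:sharp}
Let $t_0<t<t_1$ be arbitrary good times. Then the conclusion of Lemma \ref{le:B} holds for $T$, the measures $\n_{t_0},\n_t,\n_{t_1}$ and
\[
M(v_0,v_1)=\Big(\sum_{i=0,1}\sigma^{(\theta_i)}_k(h)\,v_i^{1/(N-1)}\Big)^{N-1}.
\]
\end{prop}

\begin{proof}
The function $M$ is concave because $N\ge2$. So we only have to verify $(*)$.

\smallskip\noindent{\bf 1.}
Let $h\le\delta$. Put
\[
p_i=\theta_i\big(\sigma^{(\theta_i)}_{\bar\kappa/N}(h)/\theta_i\big)^{N/(N-1)},
\]
and choose $w_i$ in \eqref{eq:slab} so that $\theta_iw_i=p_iv_i^{1/(N-1)}$. The result is
\[
\n_t(T(A,B))\ge|\Pi|\Big(\sum_{i=0,1} p_iv_i^{1/(N-1)}\Big)^{N-1}.
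\]
Since $\kappa<\bar\kappa$, \eqref{eq:taylor} gives $\delta'\in(0,\delta]$, independent of $\theta$, such that $p_i\ge\sigma_k^{(\theta_i)}(h)$ whenever $h\le\delta'$. Lemma \ref{le:A} with constant $V$ now gives $(*)$ for $h\le\delta'$.

\smallskip\noindent{\bf 2.}
For general $h$ we use an extremal plan, in the spirit of \cite{Raj12}. Let $\Pi\ne0$ be a plan on $G$ with $v_i\Pi_{t_i}\le\n_{t_i}$. Take good times $t_0=r_0<\dots<r_n=t_1$ that include $t$ and have mesh at most $\delta'/2$.

Consider the compact set of plans $\Pi'$ on $G$ with the same marginals as $\Pi$ at $t_0$ and $t_1$. For $0<j<n$ let $y_j(\Pi')$ be the largest $y\ge0$ with $y^{N-1}\Pi'_{r_j}\le\n_{r_j}$. These functions are bounded and upper semicontinuous. For some $\Pi'$ they are all positive: apply Lemma \ref{le:mcp} successively to $(r_{j-1},r_j,r_{j+1})$ and use the bounds on $\omega$.

Choose $\Pi'$ that maximizes $\prod_{0<j<n} y_j$. Set $y_0=v_0^{1/(N-1)}$ and $y_n=v_1^{1/(N-1)}$. A modification on $(r_{j-1},r_{j+1})$ changes only $y_j$. So step 1 and maximality give
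\[
\sn_k(r_{j+1}-r_{j-1})\,y_j\ge\sn_k(r_{j+1}-r_j)\,y_{j-1}+\sn_k(r_j-r_{j-1})\,y_{j+1}.
\]
Interpolate the values $y_j$ by solutions of $y''+ky=0$ between consecutive grid points. The last inequality says that the interpolant satisfies $y''+ky\le0$ in the sense of distributions. Since $kh^2<\pi^2$, Sturm comparison yields $y(t)\ge\sigma_k^{(\theta_0)}(h)y_0+\sigma_k^{(\theta_1)}(h)y_n$. This is $(*)$.
\end{proof}

\section{From the slices to the sharp condition}\label{sec:tcd}

Proposition \ref{pr:sharp} concerns one intermediate time, whereas \eqref{eq:TCD} asks for a single plan that works at all times. The inequality with the coefficients $\tau_{K,N}$ cannot be iterated without loss. We therefore iterate the slice inequality, always aiming at the reference time $s$, where $\omega=1$. Lemma \ref{le:mono} is used only at the end.

\begin{prop}[One calibrated family]\label{pr:one}
Let $\Pi^0$ be a plan on $G$. Let $v_i\colon D_i\to(0,\infty)$ be continuous with $v_i\Pi^0_i\le\m$ for $i=0,1$. Then there is a plan $\Pi$ on $G$ with the same end marginals such that
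\begin{align}
-S_{N'}(\Pi_\theta)&\ge\sum_{i=0,1}\tau^{(\theta_i)}_{\kappa,N'}(1)\int v_i^{1/N'}\dd\Pi_i,\label{eq:R}\\
-\frac1N\Ent(\Pi_\theta)&\ge\sum_{i=0,1}\alpha_i\int\log\Big(\alpha_i^{-1}\tau^{(\theta_i)}_{\kappa,N}(1)\,v_i^{1/N}\Big)\dd\Pi_i\label{eq:E}
\end{align}
for all $\theta\in(0,1)$, all $N'\ge N$, and all $\alpha_0,\alpha_1>0$ with $\alpha_0+\alpha_1=1$.
\end{prop}

\begin{proof}
The statement is unchanged if we divide $\Pi^0$ by a constant and multiply the $v_i$ by it. So we assume $|\Pi^0|=1$ and use probabilistic language.

\smallskip\noindent{\bf 1. The ends.}
Choose a reference time $s<\delta$. Then choose good times $s=t_0<t_1<\dots<t_n$ with $t_n>1-\delta$ and $n\ge2$. Apply Lemma \ref{le:mcp} on $(0,\delta)$, and its time reversal on $(1-\delta,1)$. This gives a plan $\Pi^1$ with the same end marginals as $\Pi^0$ and with
\[
(\e_s)_\sharp(\beta v_0(\gamma_0)\Pi^1)\le\m|_{D_s}=\n_s,\qquad(\e_{t_n})_\sharp(\beta v_1(\gamma_1)\Pi^1)\le\m .
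\]
Here $\beta\to1$ as $s\to0$ and $t_n\to1$. Let $\gamma$ have law $\Pi^1$ under a probability measure $\mathbb P$. Let $\nu$ be the law of $(\gamma_s,\beta v_0(\gamma_0))$, and put
\[
x_n=\gamma_{t_n},\qquad J=\beta v_1(\gamma_1),\qquad y_n=\big(\omega(t_n,x_n)J\big)^{1/(N-1)} .
\]

\smallskip\noindent{\bf 2. The recursion.}
Write $\sn=\sn_k$ and $r_j=t_j-s$. For $j=n,\dots,1$ we construct random variables $x_j\in D_{t_j}$ and $y_j$. The variable $y_j$ will be bounded and bounded away from $0$. The law of $x_j$ will be joined to $\Pi^1_s$ by a plan on $G$, and
\begin{equation}\label{eq:load}
(x_j)_\sharp\big(y_j^{N-1}\mathbb P\big)\le\n_{t_j}.
\end{equation}
These properties hold for $j=n$.

Given $(x_j,y_j)$ with $j\ge2$, apply Proposition \ref{pr:sharp} to the times $s<t_{j-1}<t_j$. The weighted end laws are $\nu$ and the law of $(x_j,y_j^{N-1})$. After enlarging the probability space, we obtain a pair $(z_j,J_j)$ with law $\nu$ and a point $x_{j-1}$. The points $z_j,x_{j-1},x_j$ lie on a curve of $G$ at these three times, and \eqref{eq:load} holds at $j-1$ with
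\[
y_{j-1}=\frac{\sn(r_j-r_{j-1})}{\sn(r_j)}J_j^{1/(N-1)}+\frac{\sn(r_{j-1})}{\sn(r_j)}\,y_j .
\]
The target $z_j$ may change from one step to the next. Only the law of $(z_j,J_j)$ is fixed.

Divide the recursion by $\sn(r_{j-1})$ and sum it, using
\[
\frac{\sn(r'-r)}{\sn(r)\,\sn(r')}=\int_r^{r'}\sn^{-2}.
\]
For $0<j<n$, with $h=r_n$ and $\theta=r_j/h$, we find
\begin{equation}\label{eq:tele}
y_j=\sum_{l>j}g_l\Big(\sigma_k^{(\theta_0)}(h)J_l^{1/(N-1)}+\sigma_k^{(\theta_1)}(h)\,y_n\Big),\qquad g_l=\frac{\int_{r_{l-1}}^{r_l}\sn^{-2}}{\int_{r_j}^{h}\sn^{-2}} .
\end{equation}
The weights $g_l$ are deterministic and sum to $1$.

By concatenation, $z_2,x_1,\dots,x_n$ lie on one curve of $G$. Gluing with $\Pi^1$ on $[0,s]$ and on $[t_n,1]$ gives a plan $\Pi^2$ on $G$. It has the original end marginals, and $\Pi^2_{t_j}$ is the law of $x_j$.

\smallskip\noindent{\bf 3. Restoring the missing dimension.}
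Put $R_j=(y_j^{N-1}/\omega(t_j,x_j))^{1/N}$. By \eqref{eq:load} we have $(x_j)_\sharp(R_j^N\mathbb P)\le\m$. Hence $\Pi^2_{t_j}=\rho_j\m$, and by Jensen's inequality
\begin{equation}\label{eq:cond}
\rho_j(x_j)^{-1/N}\ge\mathbb E[R_j\mid x_j].
\end{equation}
The times are good, so the points $(t_j,x_j)$ and $(t_n,x_n)$ are almost surely regular. Lemma \ref{le:mono} gives
\[
R_j\ge\Big(\theta_0+\frac{\theta_1}{\omega(t_n,x_n)}\Big)^{1/N}y_j^{1-1/N}.
\]
Insert \eqref{eq:tele}, use the concavity of $y\mapsto y^{1-1/N}$, and apply H\"older's inequality to each summand. The factor $\omega(t_n,x_n)$ cancels, and we obtain
\begin{equation}\label{eq:Rj}
R_j\ge\sum_{l>j}g_l\Big(\tau^{(\theta_0)}_{\kappa,N}(h)J_l^{1/N}+\tau^{(\theta_1)}_{\kappa,N}(h)J^{1/N}\Big).
\end{equation}

For $p_0,p_1>0$, concavity and \eqref{eq:coef} give
\[
\Big(\sum_i\tau^{(\theta_i)}_{\kappa,N}\,p_i\Big)^{N/N'}\ge\sum_i\tau^{(\theta_i)}_{\kappa,N'}\,p_i^{N/N'},\qquad
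\log\sum_i\tau^{(\theta_i)}_{\kappa,N}\,p_i\ge\sum_i\alpha_i\log\frac{\tau^{(\theta_i)}_{\kappa,N}\,p_i}{\alpha_i}.
\]
Apply the concave increasing functions $r\mapsto r^{N/N'}$ and $\log$ to \eqref{eq:cond} and \eqref{eq:Rj}. Then use these two inequalities and take expectations. The resulting lower bounds involve only the separate laws of $J_l$ and $J$, which are the laws of $\beta v_0$ and $\beta v_1$ under $\Pi^0_0$ and $\Pi^0_1$. This proves \eqref{eq:R} and \eqref{eq:E} for $\Pi^2_{t_j}$, with $h$ in place of $1$ and $\beta v_i$ in place of $v_i$.

\smallskip\noindent{\bf 4. The limit.}
Let $s\to0$ and $t_n\to1$, and let the mesh tend to $0$. Since $G$ is compact, a subsequence of the plans $\Pi^2$ converges weakly to a plan $\Pi$ on $G$. If grid points $t_j$ converge to $\theta\in(0,1)$, then $\Pi^2_{t_j}\to\Pi_\theta$. Lower semicontinuity of $S_{N'}$ and $\Ent$ completes the proof.
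\end{proof}

\begin{thm}[From $\BM_b$ to $\TCD_c$]\label{th:tech}
Let $N\ge2$, let $b$ and $c$ be costs, and assume $\BM_b(K,N)$. Let $\pi$ be a $c$-optimal coupling of compactly supported probability measures $\mu_i=\rho_i\m$ that is concentrated on $X^2_\ll$. Then there is a plan $\Pi$ with the following properties.
\begin{enumerate}
\item For $i=0,1$, the law of $(\gamma_i,L(\gamma))$ under $\Pi$ is the law of $(x_i,\tau(x_0,x_1))$ under $\pi$. In particular, $\Pi$ is $c$-optimal.
\item $\Pi$ satisfies \eqref{eq:TCD} for all $\theta\in(0,1)$ and $N'\ge N$.
\item If $\mu_0$ and $\mu_1$ have finite entropy, then $\Pi$ satisfies \eqref{eq:TCDe} for all $\theta\in(0,1)$.
\end{enumerate}
\end{thm}

\begin{proof}
{\bf 1.}
By inner regularity and Lusin's theorem, for each $j\ge1$ there is a compact $c$-cyclically monotone set $\Gamma^j\subseteq X^2_\ll\cap(\spt\mu_0\times\spt\mu_1)$ such that:
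\begin{itemize}
\item $\pi(\Gamma^j)\ge1-2^{-j}$;
\item $\rho_0$ and $\rho_1$ are continuous and positive on the respective projections of $\Gamma^j$;
\item $\tau(\Gamma^j)$ is covered by finitely many disjoint compact intervals $I\subset(0,\infty)$ of length at most $1/j$.
\end{itemize}
Take potentials for $\Gamma^j$ from Lemma \ref{le:pot}, and let $G^I$ be the calibrated family with $[\lambda_-,\lambda_+]=I$. Lift $\pi|_{\Gamma^j\cap\{\tau\in I\}}$ to $G^I$. Apply Proposition \ref{pr:one} with
\[
v_i=1/\rho_i,\qquad\kappa_I=\min\Big\{\min_{\lambda\in I}K\lambda^2,\ (N-1)\pi^2\Big\}-\frac1j .
\]
Let $\Pi^j$ be the sum over $I$ of the resulting plans.

All the $G^I$ are contained in one calibrated family, in which curves that meet at a time $\theta\in(0,1)$ have equal length. So the sets $\e_\theta(G^I)$ are disjoint. Consequently \eqref{eq:R} and \eqref{eq:E} can be summed over $I$.

\smallskip\noindent{\bf 2.}
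The end marginals are preserved within each class $I$. Hence the law of $(\gamma_i,L)$ under $\Pi^j$ converges to the law of $(x_i,\tau)$ under $\pi$. Moreover $\Pi^j(L<\eps)\le\pi(\tau<\eps+1/j)$, so the sequence $(\Pi^j)$ is tight by Lemma \ref{le:cpt}. Any subsequential limit $\Pi$ satisfies (i).

All the measures $\Pi^j_\theta$ are supported in the compact set $J(\spt\mu_0,\spt\mu_1)$, and $1_{\Gamma^j}\to1$ holds $\pi$-a.e. Pass to the limit in the summed inequality \eqref{eq:R}, using semicontinuity on the left and Fatou's lemma on the right.

Take first $N'=N$. The left side is bounded by \eqref{eq:jensen}, while $\tau^{(\theta)}_{\kappa,N}(1)\to\infty$ as $\kappa\uparrow(N-1)\pi^2$. Therefore $K\tau^2<(N-1)\pi^2$ almost everywhere, and so $\kappa_I\to K\tau^2$ almost everywhere. Together with (i), this gives \eqref{eq:TCD} for all $N'\ge N$.

\smallskip\noindent{\bf 3.}
If the entropies are finite, then $\log\rho_i\in L^1(\mu_i)$. In the same way \eqref{eq:E} yields
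\[
\log U_N(\Pi_\theta)\ge\sum_{i=0,1}\alpha_i\Big(\int\log\tau^{(\theta_i)}_{K,N}(L)\dd\Pi+\log U_N(\mu_i)-\log\alpha_i\Big).
\]
By \eqref{eq:coef} and the convexity of $\log\sigma^{(\theta_i)}_{K/N}(L)$ in $L^2$, the integral is at least $\log\sigma^{(\theta_i)}_{K/N}(\|L\|_{L^2(\Pi)})$. Maximizing over $\alpha_0,\alpha_1$ gives \eqref{eq:TCDe}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:glob}]
By \eqref{eq:coef}, each hypothesis implies $\wTCD^*_b(K,N)$ or $\wTCD^e_b(K,N)$ for the cost $b$ in question. This holds globally in Theorem \ref{th:main} and locally in Theorem \ref{th:glob}. Lemma \ref{le:hyp} gives $\BM_b(K,N)$. Theorem \ref{th:tech} then gives $\TCD_c(K,N)$ and $\TCD^e_c(K,N)$ for every cost $c$, and $\TCD^*_c(K,N)$ follows from \eqref{eq:coef}.
\end{proof}

\begin{rem}[The entropic inequality on subintervals]\label{re:sub}
In \cite{CM24} the entropic inequality is required between any two times of one geodesic. For our compactly supported pairs this follows as well. The plans from $\mu_0$ to $\mu_1$ with $L_\sharp\Pi=\tau_\sharp\pi$ are optimal and form a compact set. Choose one that minimizes $\int_0^1\Ent(\Pi_t)\dd t$, and let $y(t)=U_N(\Pi_t)$. The function $y$ is upper semicontinuous.

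Suppose $y(r),y(r')>0$. Let $\chi$ be the solution of $\chi''+\frac KN\|L\|^2_{L^2(\Pi)}\chi=0$ that agrees with $y$ at $r$ and $r'$. By \eqref{eq:super}, the restriction of $\Pi$ to $[r,r']$ is optimal for the cost $c(\cdot/(r'-r))$. Replace it by the plan from Theorem \ref{th:tech}. Equality in \eqref{eq:super} shows that the glued curves are geodesics, so the glued plan is a competitor. Thus $\int_r^{r'}\log y\ge\int_r^{r'}\log\chi$.

If the open set $\{y<\chi\}\subseteq(r,r')$ were nonempty, applying this to one of its components would give a contradiction. Hence $y\ge\chi$. We use this first on $[0,1]$, which shows $y>0$, and then on every subinterval.
\end{rem}

\section{Applications}\label{sec:app}

\subsection{Sharp inequalities without nonbranching}

Under the entropic condition, the sharp comparison inequalities of \cite{CM24} require timelike nonbranching. Braun \cite{Bra23} derived sharp Brunn--Minkowski, Bonnet--Myers and Bishop--Gromov inequalities from $\wTCD_p(K,N)$ without that assumption. By Theorem \ref{th:main} they now hold under the entropic and the reduced condition. We record two of them.

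\begin{cor}
Let $X$ satisfy $\wTCD^e_p(K,N)$ or $\wTCD^*_p(K,N)$ with $N\ge2$.
\begin{enumerate}
\item If $A_0,A_1$ are compact sets of positive measure with $A_0\times A_1\subseteq X^2_\ll$, then
\[
\m\big(Z_\theta(A_0\times A_1)\big)^{1/N}\ge\sum_{i=0,1}\m(A_i)^{1/N}\min_{A_0\times A_1}\tau^{(\theta_i)}_{K,N}(\tau).
\]
\item If $K>0$, then $\tau\le\pi\sqrt{(N-1)/K}$ on $X^2$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), apply \eqref{eq:TCD} to the normalized restrictions of $\m$ and use \eqref{eq:jensen}. If (ii) failed at $(x,y)$, then for small closed balls around $x$ and $y$ the right side of (i) would be infinite and the left side finite.
\end{proof}

\subsection{Generalized cones}

Let $F$ be a proper geodesic space with a Radon measure of full support. Let $f$ be a positive continuous function on an open interval $I$. The generalized cone ${}^-I\times_fF$ is globally hyperbolic, regular and geodesic \cite{AGKS23}. Only the topology of $\met$ enters our statements, and this topology is induced by a proper metric. As in \cite{CKS25}, write ${}^-I\times^N_fF$ for the cone with the measure $f^N\,\mathrm dt\otimes\m_F$. Theorem \ref{th:main} gives the following, whether or not $F$ branches.

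\begin{cor}
Let $N\ge1$. If ${}^-I\times^N_fF$ satisfies $\wTCD^e_p(K,N+1)$ for one $p\in(0,1)$, then it satisfies $\TCD_q(K,N+1)$ for all $q\in(0,1)$.
\end{cor}

This applies to the cones over Ricci limit spaces for which Ketterer \cite[Thm.\ 1.2]{Ket26} proves the entropic condition. They therefore satisfy the sharp condition, which is the one predicted in \cite[Sec.\ 7.1]{CKS25}.

\subsection{The synthetic null energy condition}

McCann \cite{McC24} expresses the null energy condition by asking for some timelike lower Ricci bound on each compact set. For a cost $b$, this means that for every compact $\mathcal K\subseteq X$ there is $K\in\R$ such that $\wTCD^e_b(K,N)$ holds for the pairs supported in $\mathcal K$.

\begin{cor}
For $N\ge2$ this condition does not depend on the cost. It is unchanged if $\wTCD^e$ is replaced by $\TCD$, $\TCD^*$, $\TCD^e$ or one of their weak versions.
\end{cor}

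\begin{proof}
The proof of Theorem \ref{th:tech} uses \eqref{eq:BM} only inside the closed unit neighbourhood of $J(\spt\mu_0,\spt\mu_1)$. For pairs supported in $\mathcal K$ we may therefore use the constant $K$ that belongs to the closed unit neighbourhood of $J(\mathcal K,\mathcal K)$.
\end{proof}

\end{document}
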